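\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mb}{\overline{M}}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[On the gap between maximal and generic rank]{On the gap between maximal and generic rank\\ for real forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal real Waring rank of forms of degree $d$ in $n$ variables exceeds the generic complex rank by $O_n(d^c)$, where the exponent $c$ does not depend on $n$. The same estimate holds for all typical ranks and for the maximal complex rank.
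\end{abstract}

\maketitle

\section{Introduction}

The rank of a symmetric tensor, that is, of a form $f$ of degree $d$ in $n$ variables, is the least number of terms in an expression $f=\sum_i\lambda_il_i^d$ with $l_i$ linear. Over the complex numbers, the theorem of Alexander and Hirschowitz \cite{AH} says that for $d\ge5$ a general form has rank
$$g(n,d)=\left\lceil\frac1n\binom{n+d-1}{d}\right\rceil .$$
Over the real numbers several ranks may occur on open sets. These \emph{typical ranks} form an interval of integers starting at $g(n,d)$; see \cite{BT,BBO}. One would like to know how long this interval is and, more generally, how far the rank of an arbitrary form can be from $g(n,d)$.

For binary forms the answer is complete. The typical ranks go up to $d$, about twice the generic rank \cite{CO,CR,Ble}. The algebraic boundaries between them were described by Lee and Sturmfels \cite{LS} for the smallest rank, and by Brambilla and Staglian\`o for the others, first in degree at most eight \cite{BS1} and then in any degree \cite{BS2}.

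With more variables, the typical ranks have been studied in low degree \cite{BBO,MMSV}. The general upper bound is that of Blekherman and Teitler \cite{BT}: every real or complex form has rank at most $2g(n,d)$. Over the complex numbers this was lowered to $2g(n,d)-1$ in \cite{BHMT}; the bounds of \cite{Jel,BDP} are weaker when $n\ge3$ is fixed and $d$ is large. These results leave a gap of order $d^{n-1}$, as large as the generic rank itself. For $n=2$ and $n=3$ there really is a gap of this order, since ternary monomials reach rank about $d^2/4$ \cite{CCG}. On the other hand, for $m\times m\times m$ tensors without symmetry, Buczy\'nski and Micha{\l}ek \cite{BM} recently proved that the maximal rank is $m^2/3+O(m^{3/2})$, so that it has the same leading term as the generic rank.

Here we prove that the order of the gap stays bounded when the number of variables grows: there is an absolute constant $c$ such that every real form of degree $d$ in $n$ variables has real rank at most
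$$g(n,d)+O_n(d^c).$$
Thus, for large $n$, the maximal rank and all the typical ranks are given by the polynomial $\frac1n\binom{n+d-1}{d}$ in $d$, of degree $n-1$, apart from a bounded number of its lowest terms. Our value of $c$ is large, and the bound says nothing new for small $n$.

The proof constructs a vanishing linear combination of about $g(n,d)$ real powers whose tangent spaces span all forms. To lose so little, we assemble it from only $O_n(d^2)$ vanishing sums, each of them very large and with almost independent tangent spaces. The matroid union theorem is then used to fill the space which they leave free.

Section~\ref{secRank} reduces the problem to interpolation in one variable fewer. Sections~\ref{secStars} and~\ref{secCube} prepare the two tools, star configurations and interpolation by multi-affine polynomials. They are combined in Section~\ref{secSlice} to obtain the key estimate, Proposition~\ref{propSlice}. The main result is Theorem~\ref{main}, proved in Section~\ref{secMain}.

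\section{Real rank of forms}\label{secRank}

\subsection{Vanishing sums}
By apolarity we regard a form of degree $d$ in $n$ variables as a linear functional on the homogeneous polynomials of degree $d$ on $\RR^n$. Powers of linear forms become evaluations $\ev_v$ at vectors $v\ne0$. We write $T_v$ for the span of $\ev_v$ and of the first derivatives at $v$; it is the affine tangent space to the Veronese variety.

A \emph{regular zero of length $r$} is a zero of the map
$$(\lambda_i,v_i)_{1\le i\le r}\longmapsto\sum_{i=1}^r\lambda_i\ev_{v_i},\qquad \lambda_i\in\RR,\quad v_i\in\RR^n\setminus\{0\},$$
at which the differential is surjective. Its use rests on a standard observation.

\begin{lemma}\label{lemZero}
If a regular zero of length $r$ exists, then every real form has real rank at most $r$, and every complex form has complex rank at most $r$. In the real case the points $[v_i]$ can be taken in any given nonempty open subset of $\PP^{n-1}(\RR)$.
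\end{lemma}
\begin{proof}
Over either field, the image of a neighbourhood of the regular zero contains a neighbourhood of $0$. Rescaling the $\lambda_i$, we reach every form. Moreover $\mathrm{GL}_n(\RR)$ preserves regular zeros, and it can move any finite subset of $\PP^{n-1}(\RR)$ into a given open set.
\end{proof}

\subsection{Slices}
From now on $n=p+2$, and $U_e=\RR[y_0,\ldots,y_p]_e$. The space of polynomials of degree $d$ in $z,y_0,\ldots,y_p$ is the direct sum of the \emph{slices} $z^{d-e}U_e$, $0\le e\le d$. The next lemma says that a point may spend $p+1$ of its $n$ parameters on one slice and the last parameter on either adjacent slice, and that this choice is free for each point. The degeneration is in the spirit of the Horace method \cite{AH} and of the tropical method of \cite{Dra}, but it has to preserve a vanishing sum.

\begin{lemma}\label{lemSlices}
For $0\le e\le d$ let $Z_e$ be a finite, possibly empty, family of nonzero vectors of $\RR^{p+1}$, satisfying in $U_e^*$ a relation $\sum_{v\in Z_e}a_v\ev_v=0$ with all $a_v\neq0$. For each $v\in Z_e$ choose $\sigma(v)\in\{e-1,e+1\}\cap[0,d]$, and put
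$$\delta_e=\codim_{U_e^*}\Big(\sum_{v\in Z_e}T_v+\langle\ev_v:\sigma(v)=e\rangle\Big).$$
Then there is a regular zero of length $\sum_e(|Z_e|+\delta_e+1)$ for forms of degree $d$ in $n$ variables.
\end{lemma}
\begin{proof}
Let $X_e$ consist of $\delta_e+1$ general vectors. Consider the map $F_0$ with values in $\bigoplus_eU_e^*$ whose component of index $e$ is
$$\sum_{v\in Z_e}a_v\ev_v+\sum_{\sigma(v)=e}b_v\ev_v+\sum_{x\in X_e}c_x\ev_x ,$$
where all the vectors and all the coefficients are variables. At the given vectors and $a_v$, with $b=c=0$, it vanishes and is a submersion. So its zero set is a manifold near this point.

No coordinate $b_v$ vanishes identically on the tangent space of this manifold. Indeed, let $e=\sigma(v)$ and let $x$ be the last vector of $X_e$. The partial derivatives of $F_0$ other than $\partial/\partial c_x$ already span $U_e^*$. If $\ev_v$ is redundant among them, we have a relation involving $b_v$. Otherwise the coefficient of $\ev_v$ in an expansion in these generators is a well defined nonzero linear function on $U_e^*$, which does not vanish at the general $\ev_x$; again we have such a relation. Hence $F_0$ is a submersion at a nearby zero where all $a_v$ and $b_v$ are nonzero.

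We now deform $F_0$ to a map $F_t$. A vector $v\in Z_e$ with $\sigma(v)=e\pm1$ contributes
$$a_v(b_v/a_v)^j\,t^{j^2-j}\,\ev_v$$
to the component of index $e\pm j$, for every integer $j$ for which this index lies in $[0,d]$. A vector $x\in X_e$ contributes $c_xt^{j^2}\ev_x$ to the component of index $e+j$. This is smooth in all the variables near our zero, and gives $F_0$ for $t=0$. So for small $t\ne0$ the map $F_t$ also has a zero at which it is a submersion. Multiply the component of index $i$ by $t^{-i^2}$. The coefficients with which a given vector $v$ appears then form a geometric progression in $i$, say $\lambda z^{d-i}$, and these are the components of $\lambda\,\ev_{(z,v)}$. We have obtained a regular zero.
\end{proof}

\section{Star configurations}\label{secStars}

\subsection{Exterior powers}
Identify $\RR^{p+1}$ with the polynomials of degree at most $p$ in a variable $X$. For a set $S$ of $p$ numbers let $v_S=\prod_{x\in S}(X-x)$. The \emph{star} on a set $\Xi$ of $k$ numbers, called its \emph{nodes}, is the set of the $\binom kp$ vectors $v_S$ with $S\subset\Xi$. These configurations carry the Gaussian cubature formulas of Berens, Schmid and Xu \cite{BSX}, which suggested Lemma~\ref{lemPencil} below.

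Put $\ell=e+p$, let $L$ be the space of polynomials in $X$ of degree less than $\ell$, and let $M=L^*$. We denote by $\eps(x)\in M$ the evaluation at $x$. For $f\in U_e$, the product of $f(v_{\{x_1,\ldots,x_p\}})$ with $\prod_{i<j}(x_i-x_j)$ is alternating and of degree less than $\ell$ in each $x_i$. This gives an injection $U_e\to\Lambda^pL$, which is an isomorphism for dimension reasons. Thus
$$U_e^*=\Lambda^pM .$$
Here $\ev_{v_S}$ is a nonzero multiple of $\eps(x_1)\wedge\cdots\wedge\eps(x_p)$, and $T_{v_S}$ is spanned by this vector and its $p$ partial derivatives.

\begin{lemma}\label{lemStar}
Consider a star with $k$ nodes, and a linear form $h$ vanishing at none of its points. If $e\ge k-p+1$, the functionals $\ev_{v_S}$ are independent on $hU_{e-1}$. If $e\ge2(k-p)+2$, the spaces $T_{v_S}$ impose $(p+1)\binom kp$ independent conditions on $hU_{e-1}$.
\end{lemma}
\begin{proof}
Let $h_x$ be the linear form $v\mapsto v(x)$. The product $f_S=\prod_{x\in\Xi\setminus S}h_x$ vanishes at all points of the star except $v_S$. Use the multiples of $hf_S$ for the first claim and those of $hf_S^2$ for the second.
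\end{proof}

\subsection{Pencils}
Given monic polynomials $\Phi,\Psi$ of degree $k$, we put
$$P_j=(1-s_j)\Phi+s_j\Psi,\qquad s_j=j/4,\qquad 0\le j\le4,$$
and we always assume that each $P_j$ has distinct roots. Let
$$k_e=p+\lfloor (e-2)/2\rfloor .$$

\begin{lemma}\label{lemPencil}
Let $p\ge3$, $e\ge2$ and $k=k_e$. Assume that $\Phi,\Psi$ are coprime and that the $P_j$ have real roots. Then the points of the five stars on the roots of $P_0,\ldots,P_4$ satisfy a relation $\sum a_v\ev_v=0$ in $U_e^*$ with all $a_v\ne0$.
\end{lemma}
\begin{proof}
Put $\nu=e-2(k-p)\in\{2,3\}$, and let $L'$ be the space of polynomials of degree less than $\ell-k=k-p+\nu\le k$. The span $A_j\subset M$ of the evaluations at the roots of $P_j$ is $(P_jL')^\perp$. The sum $\Phi L'+\Psi L'$ is direct, so its annihilator $B$ has dimension $2k-\ell=p-\nu$. We have $M/B=L'^*\oplus L'^*$ and
$$A_j/B=\{(s_j\eta,(s_j-1)\eta):\eta\in L'^*\}.$$
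Take general $\eta_1,\ldots,\eta_\nu\in L'^*$ and a splitting of $M\to M/B$. Let $\omega(s)\in\Lambda^pM$ be the wedge product of a basis of $B$ and of the lifts of the vectors $(s\eta_i,(s-1)\eta_i)$. It is a polynomial in $s$ of degree at most $3$, whence
$$\sum_{j=0}^4(-1)^j\binom4j\omega(s_j)=0 .$$
Since $\omega(s_j)\in\Lambda^pA_j$, this is a relation among the points of the five stars.

The coefficients of $\omega(s_j)$ are the Pl\"ucker coordinates of a general $p$-dimensional subspace of $A_j=\RR^k$ containing $B$. They are all nonzero provided that no nonzero vector of $B$ has $p$ zero coordinates. Let $\sum_xw_x\eps(x)\in B$, the sum being over the roots of $P_j$, and take $i\ne j$. Then $\sum_xw_xP_i(x)f(x)=0$ for all $f\in L'$, and $P_i(x)\ne0$. So either $w=0$, or more than $\ell-k>k-p$ of the $w_x$ are nonzero.
\end{proof}

We call the five stars of Lemma~\ref{lemPencil} a \emph{large pencil of level $e$}. A \emph{small pencil of level $e$} is given by polynomials $\Phi,\Psi$ of degree $k_e-2$ and two further numbers $u,u'$. Its points are the $v_{S\cup\{u,u'\}}$, where $S$ is a set of $p-2$ roots of one of the $P_j$. Each of its five parts, which we also call stars, is a subset of a star with $k_e$ nodes. For $p\ge5$ a general small pencil satisfies a relation in $U_e^*$ with nonzero coefficients: apply Lemma~\ref{lemPencil} with $p-2$ in place of $p$, and then the linear map $v\mapsto(X-u)(X-u')v$.

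An ordering of the roots of each $P_j$ labels the points of a pencil.

\begin{lemma}\label{lemMono}
The complex variety of pairs $(\Phi,\Psi)$ of degree $k\ge2$, together with an ordering of the roots of each $P_j$, is irreducible. The points where all roots are real are Zariski dense in it.
\end{lemma}
\begin{proof}
It is a covering, with group $\mathfrak S_k^5$, of the complement of five distinct irreducible hypersurfaces, the discriminants of the $P_j$. The monodromy group surjects onto each factor, since the covering which orders the roots of a single $P_j$ is an open subset of an affine space. A small loop around a general point of the $j$-th discriminant acts as a transposition in the $j$-th factor and trivially in the others. Its conjugates generate that factor, so the monodromy group is $\mathfrak S_k^5$. Finally all roots are real when $\Phi$ has distinct real roots and $\Psi$ is real and close to $\Phi$.
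\end{proof}

\begin{remark}\label{remGeneral}
Take a general family of real pencils, and a collection of spaces $T_v$ and $\langle\ev_v\rangle$ specified by their labels. By Lemma~\ref{lemMono} and semicontinuity, we may bound the dimension of their sum from below after specializing the pencils, \emph{and after reordering the nodes of each star as we please}. The specialized $\Phi,\Psi$ need not be coprime.
\end{remark}

\section{Multi-affine interpolation}\label{secCube}

For a finite set $S$ let $Q_S=\bigotimes_{t\in S}\langle\alpha_t,\beta_t\rangle$, a space of dimension $2^{|S|}$. It has a basis $(\beta_J)_{J\subset S}$, where $\beta_J$ has the factor $\beta_t$ for $t\in J$ and $\alpha_t$ otherwise. For $x\in\RR^S$ put
$$[x]=\bigotimes_{t\in S}(\alpha_t+x_t\beta_t)=\sum_Jx^J\beta_J,$$
and let $\Theta_x$ be the span of $[x]$ and its partial derivatives. Thus $Q_S$ is dual to the multi-affine polynomials, and $[x]$ is the evaluation at $x$. Given $a,b\in\RR^S$, consider the five collinear points $x^j=(1-s_j)a+s_jb$. We use two kinds of subspaces of $Q_S$:
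\begin{itemize}
\item an \emph{ordinary space} is $\sum_jW_j$, where each $W_j$ is one of $0$, $\langle[x^j]\rangle$, $\Theta_{x^j}$;
\item a \emph{thick space} with \emph{core} $D\subset S$ is $Q_D\otimes\sum_j\Theta_{x^j}$, where now $a,b\in\RR^{S\setminus D}$.
\end{itemize}
The five choices, or the core, are the \emph{type} of the space. In this section all spaces are general, that is, the coordinates of all their parameters $a,b$ are algebraically independent.

\subsection{Separation by Hamming distance}

\begin{lemma}\label{lemBall}
Let $|S|\ge9$ and $J_0\subset S$. The projection of $\bigoplus_j\Theta_{x^j}$ to the span of the $\beta_J$ with $|J\triangle J_0|\le9$ is injective. In particular the sum of the $\Theta_{x^j}$ is direct.
\end{lemma}
\begin{proof}
Put $y_t=1/x_t$ for $t\in J_0$ and $y_t=x_t$ otherwise. Up to the factor $x^{J_0}$, we must show that the multi-affine polynomials in $y$ of degree at most $9$ have arbitrary first jets at the five points. Fix one of the points. With any eight of the variables, two for each remaining point, we form a product of linear factors which vanishes doubly at the remaining points and not at the fixed one. For each $t$ we may choose the eight variables different from $y_t$, and multiply by a linear function of $y_t$ vanishing at the fixed point. This gives all first jets there.
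\end{proof}

\begin{lemma}\label{lemThick}
Let $h\ge100$. Consider at most $h^2$ thick spaces whose cores satisfy $|S\setminus(D_i\cup D_{i'})|\ge h$ for all $i,i'$. Then their sum is direct.
\end{lemma}
\begin{proof}
Choose subsets $J_i\subset S$ independently and uniformly at random. For $i\ne i'$, the probability that $J_i\triangle J_{i'}$ has at most $18$ elements outside $D_i\cup D_{i'}$ is at most $2^{-h}\sum_{j\le18}\binom hj\le2^{-h}(h/6)^{18}$, which is less than $h^{-4}$. So there is a choice for which this never happens.

Rescale the coordinates of the parameters of the $i$-th space by $\lambda^{\pm1}$, so that $\beta_J$ is multiplied by $\lambda^{|(J\triangle J_i)\setminus D_i|}$ up to a common factor, and let $\lambda\to0$. By Lemma~\ref{lemBall} the limit lies in the span of the $\beta_J$ with $|(J\triangle J_i)\setminus D_i|\le9$. These sets of basis vectors are pairwise disjoint, and we conclude by semicontinuity.
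\end{proof}

\subsection{Stationarity}
The first half of the next proof is the stationarity argument of \AA dlandsvik \cite{Adl}, Nenashev \cite{Nen}, and Blomenhofer and Casarotti \cite{BC}. The second half replaces the irreducibility of the representation, which is assumed in \cite{BC} and fails here.

\begin{lemma}\label{lemStat}
Let $q=|S|\ge9$, $w\ge5(q+1)$ and $\kappa\ge q^{11}w$. Let $A$ be a sum of ordinary and thick spaces, the dimensions of the thick ones adding up to at most $w$. If $\codim A>\kappa$, then $W\cap A=0$ for a further ordinary space $W$.
\end{lemma}
\begin{proof}
Suppose $W\cap A\ne0$. As long as it enlarges the intersection with $W$, add to $A$ a new general space of a type already present. After at most $5(q+1)$ steps we reach a sum $A_1$ such that no such addition enlarges $K=W\cap A_1$. Replace one summand of $A_1$ by a new general space of the same type. The new intersection with $W$ is contained in $K$ and has the same dimension, so it is $K$. Replacing all the summands in turn, we see that $K$ lies in a copy of $A_1$ whose parameters are independent of those defining $K$. Hence $K$ is contained in the intersection $C$ of the spaces $A_1$ over all values of the parameters for which $\dim A_1$ is maximal.

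The space $C$ is invariant under the affine substitutions of each coordinate $x_t$. The dilations show that it is spanned by some of the $\beta_J$, and the translations show that if it contains $\beta_J$ then it contains $\beta_{J'}$ for all $J'\supset J$. Since $0\ne K\subset C\cap W$, Lemma~\ref{lemBall} with $J_0=\emptyset$ implies that $C$ contains some $\beta_J$ with $|J|=9$.

For every subset of $S$ with nine elements choose a permutation of $S$ taking $J$ to it, and add to $A_1$ general thick spaces whose cores are the permuted cores of $A_1$. Ordinary types are invariant under permutations. So the resulting sum contains the corresponding permuted copies of $C$, and hence every $\beta_{J'}$ with $|J'|\ge9$. Counting what we have added gives
$$\codim A\le5(q+1)w+\binom q9(5q+6)w+q^8\le\kappa . \qedhere$$
\end{proof}

We write $y_+=\max(y,0)$.

\begin{corollary}\label{corSpan}
With $q,\kappa$ as in Lemma~\ref{lemStat}, consider ordinary spaces whose dimensions add up to $\nu$. Assume that the dimensions of those involving some $\Theta_{x^j}$ add up to at most $2^q-\kappa$. Then the sum of all the spaces has codimension at most $(2^q+5\kappa-\nu)_+$.
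\end{corollary}
\begin{proof}
Start with the spaces involving some $\Theta_{x^j}$. Add the others, each of dimension at most $5$, as long as the total dimension does not exceed $2^q-\kappa$. By Lemma~\ref{lemStat} the sum so far is direct, and if no space is left we are done. Otherwise the codimension is less than $\kappa+5$, and at least $(\nu-2^q+\kappa)/5$ nonzero spaces are left. Each of them contains $[x]$ for a general $x$, so it lowers the codimension if this is positive. The final codimension is at most $\frac15(2^q+4\kappa+25-\nu)_+$.
\end{proof}

\section{Interpolation in one slice}\label{secSlice}

Let $K_p=\binom{3p}{p}$. We consider a general family of real pencils of levels $e-1$, $e$ or $e+1$, at most $20K_p(e+p)$ of which are small. Each pencil is declared to be \emph{double}, \emph{simple} or \emph{optional}; double pencils must have level $e$. Let $Z''$, $Z'$ and $Z$ be the sets of points of the pencils of these three classes, and let $m''$, $m'$ and $m$ be the numbers of stars in the large pencils of each class. Put
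$$R=\dim U_e-(p+1)|Z''|-|Z'|,\qquad\rho=2^p-(p+1)m''-m' .$$
For a set $Y\subset Z$ of deleted points, define
$$\delta(Y)=\codim_{U_e^*}\Big(\sum_{v\in Z''}T_v+\langle\ev_v:v\in Z'\cup(Z\setminus Y)\rangle\Big).$$

\begin{proposition}\label{propSlice}
Let $p$ be sufficiently large, and let $e$ be sufficiently large in terms of $p$. Assume that
$$\rho\ge\frac{2^p}{4p},\qquad1.95\,\rho\le m\le2.05\,\rho,$$
and that at least $6K_p(e+p)$ small pencils are optional. Then every $Y\subset Z$ satisfies one of the inequalities
\begin{align}
\delta(Y)&\le\tfrac13|Y|,\label{few}\\
\delta(Y)&\le R-\tfrac23|Z\setminus Y|+O_p(e^{108}).\label{many}
\end{align}
\end{proposition}

\begin{remark}
The number $R$ is the expected dimension left by the double and simple points, and there are about $2R$ optional points. The constants $\frac13$ and $\frac23$ are far from sharp. What matters is that the only additive error has an exponent independent of $p$.
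\end{remark}

\begin{proof}
Put $w=p^42^{p/2}$ and $\kappa=p^{11}w$. Since $p$ is large, $\kappa\le\rho/1000$. The number of large pencils is bounded in terms of $p$. There are five steps.

\medskip
\noindent
\emph{The degeneration.}
\medskip

Let $g=\lfloor\ell/2\rfloor$, and fix distinct real numbers $\xi_0,\ldots,\xi_g$. For $1\le t\le g$ put $\alpha_t=\eps(\xi_t)$, $\beta_t=\eps'(\xi_t)$ and $M_t=\langle\alpha_t,\beta_t\rangle$. Let $M_0=\langle\eps(\xi_0)\rangle$ if $\ell$ is odd, and $M_0=0$ otherwise. Then $M=\bigoplus_{t\ge0}M_t$. With $\Mb=M/M_0$, the space $\Lambda^p\Mb$ is the direct sum of the \emph{blocks}
$$\bigotimes_{t\in I}\Lambda^2M_t\otimes\bigotimes_{t\in S}M_t\ \simeq\ Q_S,$$
indexed by the pairs $(I,S)$ of disjoint subsets of $\{1,\ldots,g\}$ with $2|I|+|S|=p$. Let $\gamma_\tau$ be the automorphism of $M$ which fixes $M_0$ and the $\alpha_t$, and divides the $\beta_t$ by $\tau$. If $x=\xi_t+\tau y+O(\tau^2)$, then as $\tau\to0$
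\begin{equation}\label{limit}
\gamma_\tau\eps(x)\to\alpha_t+y\beta_t,\qquad\tau\gamma_\tau\eps'(x)\to\beta_t .
\end{equation}

For a pencil $i$ let $k(i)$ be the one among $k_{e-1},k_e,k_{e+1}$ which corresponds to its level. We have $0\le k(i)-g\le p/2$. To the pencil we attach sets $E_i\subset D_i\subset\{1,\ldots,g\}$ with $|D_i\setminus E_i|=k(i)-g$, as follows. For the large pencils, $E_i$ is empty and the $D_i$ are disjoint from each other and from a fixed set $D_*$ with $\lfloor p/2\rfloor$ elements. Let $\Omega$ be the union of $D_*$ and of these $D_i$; its size is bounded in terms of $p$. For the small pencils, $D_i\setminus E_i\subset D_*$, and the $E_i$ are distinct two-element sets disjoint from $\Omega$. This is possible because there are only $O_p(e)$ small pencils.

The \emph{standard specialization} of the pencil $i$ is
$$\Phi=\prod_{t\notin D_i}(X-\xi_t-\tau a_t)\prod_{t\in D_i\setminus E_i}(X-\xi_t)(X-\xi_t-\tau),$$
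with $\Psi$ defined in the same way by numbers $b_t$, and with $\{u,u'\}=\{\xi_t:t\in E_i\}$ if the pencil is small. The parameters $a,b$ are general, and independent for different pencils. For $t\notin D_i$ the polynomial $P_j$ has a root $\xi_t+\tau x^j_t+O(\tau^2)$, where $x^j=(1-s_j)a+s_jb$.

Suppose that the pencil is large, that $|S|=p$ and that $S\cap D_i=\emptyset$. Its $j$-th star has exactly one point $v$ whose nodes tend to the $\xi_t$, $t\in S$. We say that $v$ \emph{lies over} $S$. By \eqref{limit}, the spaces $\gamma_\tau\langle\ev_v\rangle$ and $\gamma_\tau T_v$ tend to $\langle[x^j]\rangle$ and $\Theta_{x^j}$ in the block $(\emptyset,S)$.

\medskip
\noindent
\emph{Random orderings.}
\medskip

Let $Z_{\rm l}$ and $Z_{\rm s}$ be the parts of $Z$ coming from large and small pencils, and set
$$\mu=\sum_\Sigma\frac{|Y\cap\Sigma|}{|\Sigma|},$$
where $\Sigma$ runs over the $m$ stars in $Z_{\rm l}$. As Remark~\ref{remGeneral} allows, we order the nodes of these specialized stars independently and uniformly at random. The point of $\Sigma$ lying over a given $S$ then has a uniformly distributed label. We shall use two elementary inequalities: if $y$ is a sum of independent variables with values in $\{0,1\}$, and $\theta>0$, then
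\begin{equation}\label{moment}
\EE(y-\theta)_+\le\frac{\EE y^2}{4\theta}\le\frac{\EE y\,(\EE y+1)}{4\theta}.
\end{equation}

\medskip
\noindent
\emph{The case $\mu\le m/2$.}
\medskip

We prove \eqref{few}. Form three disjoint groups of $2\ell K_p$ optional small pencils. One of the groups has at most $\frac13|Y\cap Z_{\rm s}|$ deleted points. We restore them, which changes $\delta(Y)$ by at most their number, and we specialize this group in the following way.

Given $u\ne u'$, the space $\eps(u)\wedge\eps(u')\wedge\Lambda^{p-2}M$ can be spanned by the points of $K_p$ small pencils. Indeed, take $\ell-2$ further numbers and divide them into $3p$ nearly equal parts. Any $p-2$ of the numbers lie in a union of $p$ parts, and such a union, having at most $\ell/3+p$ elements, can be included among the roots of $\Phi$. We do this for the $g$ pairs $(\xi_t,\xi_t+\tau)$ and, if $\ell$ is odd, for $\ell-1$ distinct pairs $(\xi_0,x)$. There are at most $2\ell$ pairs in all. After applying $\gamma_\tau$, the limit of the span contains $M_0\wedge\Lambda^{p-1}M$ and all the blocks with $I\ne\emptyset$.

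Give the large pencils their standard specialization, and consider a block $(\emptyset,S)$. Discard the large pencils with $D_i\cap S\ne\emptyset$, of which there are at most $p$. Let $y_S$ be the number of deleted points of the other large pencils lying over $S$. The double, simple and undeleted optional points over $S$ give general ordinary spaces in $Q_S$, whose dimensions add up to at least
$$2^p-\rho+m-y_S-5p(p+1).$$
By Corollary~\ref{corSpan} their sum has codimension at most $(y_S-0.9\rho)_+$. Since $\EE y_S\le\mu\le1.025\rho$, inequality \eqref{moment} bounds the expectation of this number by $\mu/3$. The number of sets $S$ is $\binom gp$, which is at most $|\Sigma|$ for every $\Sigma$. So for some ordering the codimensions add up to at most $\frac13|Y\cap Z_{\rm l}|$. Semicontinuity now gives \eqref{few}.

\medskip
\noindent
\emph{The case $\mu>m/2$: choice of the vectors.}
\medskip

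We prove \eqref{many}. Give all the pencils their standard specialization. For each set $S$ with $p$ elements disjoint from $\Omega$, let $n_S$ be the number of points of $Z_{\rm l}\setminus Y$ lying over $S$, and select $\min(n_S,\lfloor0.9\rho\rfloor)$ of them. We have $\EE n_S=m-\mu\le1.025\rho$, so by \eqref{moment} the expected number of selected points over $S$ is at least $0.7(m-\mu)$. For large $e$ the number of these sets $S$ is at least $0.99|\Sigma|$ for every $\Sigma$. We may therefore fix an ordering for which at least $\frac23|Z_{\rm l}\setminus Y|$ points are selected.

Consider the family consisting of a basis of $T_v$ for each $v\in Z''$, and of the $\ev_v$ with $v$ in $Z'$, in $Z_{\rm s}\setminus Y$, or selected. It has at least $\dim U_e-R+\frac23|Z\setminus Y|$ members. Thus it suffices to show that the space of relations among their images in $\Lambda^p\Mb$ has dimension $O_p(e^{108})$ for small $\tau\neq0$.

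Two nodes of a star may tend to the same $\xi_t$, and we do not follow the individual tangent spaces there. Instead we enlarge them. For the $j$-th star of the pencil $i$, let $A(\tau)\subset\Mb$ be the span of the $M_t$ with $t\in E_i$ and of the $\gamma_\tau\eps(x)$ with $P_j(x)=0$. By \eqref{limit} it tends to the space of the same dimension
$$A(0)=\bigoplus_{t\in D_i}M_t\oplus\bigoplus_{t\notin D_i}\langle\alpha_t+x^j_t\beta_t\rangle .$$
To each star not contained in $Z_{\rm l}$ we attach the space
$$H(\tau)=\begin{cases}
\Lambda^{p-1}A(\tau)\wedge\Mb&\text{if the pencil is large and double,}\\
\Lambda^pA(\tau)&\text{if it is large and simple,}\\
M_t\wedge M_{t'}\wedge\Lambda^{p-3}A(\tau)\wedge\Mb&\text{if it is small and }E_i=\{t,t'\}.
\end{cases}$$
There are automorphisms of $\Mb$ which tend to the identity, fix the $M_t$ with $t\in E_i$, and take $A(0)$ to $A(\tau)$. So $H(\tau)$ has constant dimension and tends to $H(0)$.

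After applying $\gamma_\tau$, the members of our family coming from the star lie in $H(\tau)$. They are independent there by Lemma~\ref{lemStar}, because $\Lambda^p\Mb$ is dual to $U_e$ if $\ell$ is even and to $h_{\xi_0}U_{e-1}$ if $\ell$ is odd. By semicontinuity, it is now enough to bound the kernel of the addition map
\begin{equation}\label{addition}
\bigoplus H(0)\ \oplus\ \bigoplus\langle[x^j]\rangle\longrightarrow\Lambda^p\Mb,
\end{equation}
where the second sum consists of the limits of the selected points.

\medskip
\noindent
\emph{The case $\mu>m/2$: the relations.}
\medskip

Complete the obvious basis of $A(0)$ by the $\beta_t$ with $t\notin D_i$. The space $H(0)$ is spanned by wedge products of basis vectors having at most one factor outside $A(0)$. Hence it is the sum of its components in the blocks, and \eqref{addition} splits accordingly. The component of $H(0)$ in the block $(I,S)$ is zero unless
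\begin{equation}\label{touch}
E_i\subset I\cup S\quad\text{and}\quad|I\setminus D_i|\le1,
\end{equation}
and it is always contained in $Q_{S\cap D_i}\otimes\Theta_{x^j}$.

Fix a block to which some pencil contributes, and let $q=|S\setminus\Omega|$. By \eqref{touch} we have $|I\setminus\Omega|\le3$. Therefore only $O_p(e^{108})$ such blocks have $q\le105$. At most $\binom p2$ small pencils contribute to any block, so each of these blocks has a kernel of dimension $O_p(1)$. We claim that there is no kernel when $q\ge106$.

Call a contributing pencil \emph{exceptional} if it is small, or if $D_i$ meets $I\cup S$. Let $s$ be the number of large pencils with $D_i\cap S\neq\emptyset$, and put $h=q+s-6\ge100$. By \eqref{touch}, at most $\binom{q+3}2$ small pencils contribute, and so do at most two large pencils with $D_i\cap I\ne\emptyset$, since their sets $D_i$ are disjoint. So there are at most $\binom{q+3}2+s+2\le h^2$ exceptional pencils. For any two of them,
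$$|S\setminus(D_i\cup D_{i'})|\ge(q-4)+(s-2)=h .$$
The contribution of an exceptional pencil lies in a general thick space with core $S\cap D_i$. By Lemmas~\ref{lemBall} and~\ref{lemThick}, the contributions of all their stars are independent. Moreover the dimensions of these thick spaces add up to at most $p^2\cdot2^{p/2+2}\cdot5(p+1)\le w$.

The other pencils contribute general ordinary spaces. If $I=\emptyset$, their dimensions add up to at most $2^p-\rho+0.9\rho$, the selected points included. If $|I|=1$, only double stars contribute, each with a line, and the total is at most $m''\le2^p/(p+1)$ in a block of dimension $2^{p-2}$. In both cases the total is less than $\dim Q_S-w-\kappa$, so by Lemma~\ref{lemStat} we can add these spaces one at a time keeping the sum direct. If $|I|\ge2$ there are none. This proves the claim, and \eqref{many} follows.
\end{proof}

\section{Maximal and typical ranks}\label{secMain}

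We can now state and prove the main result.

\begin{theorem}\label{main}
There is an absolute constant $c$ with the following property. For every $n$ there is a constant $C_n$ such that, for all $d\ge1$, every real form of degree $d$ in $n$ variables has real rank at most
$$\frac1n\binom{n+d-1}{d}+C_nd^c .$$
The same bound holds for the complex rank of complex forms. In particular, all typical ranks are equal to $\frac1n\binom{n+d-1}{d}+O_n(d^c)$, and their number is $O_n(d^c)$.
\end{theorem}

\begin{remark}
The proof gives the exponent $109$ for all sufficiently large $n$; we have not tried to lower it. Ternary monomials show that an exponent valid for all $n$ is at least $2$. We do not know whether, for large fixed $n$, the difference between the maximal and the generic rank is bounded independently of $d$.
\end{remark}

\begin{proof}
The rank is always at most $\binom{n+d-1}d=O_n(d^{n-1})$. So by enlarging $c$ we may disregard finitely many values of $n$, and we assume that $n=p+2$ is large. Typical ranks are at least $\frac1n\binom{n+d-1}d$ by counting parameters. By Lemma~\ref{lemZero} it remains to find, for large $d$, a regular zero of length $\frac1n\binom{n+d-1}d+O_n(d^{109})$. Below, the symbol $O$ without a subscript has an absolute constant.

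\medskip
\noindent
\emph{The number of pencils in each slice.}
\medskip

Let $N_e=\dim U_e$ and $b_e=\binom{k_e}p$. For $e_0\le e\le d$, the set $Z_e$ will consist of $\pi_e$ large pencils and $6K_p(e+p+1)$ small pencils of level $e$, all general. For $e<e_0$ it will be empty. The small pencils have $f_e=O_p(e^{p-1})$ points in all, and
$$z_e:=|Z_e|=5\pi_eb_e+f_e .$$
We take $e_0$, depending only on $p$, so large that Proposition~\ref{propSlice} applies for $e\ge e_0$ and that for $e\ge e_0-1$
$$|N_{e+1}/N_e-1|\le n^{-3},\qquad|2^pb_e/N_e-1|\le n^{-3},\qquad f_e\le n^{-3}N_e .$$

We define $\pi_e$ together with auxiliary numbers $u_e$; one may think of $u_e$ as the number of points of $Z_e$ to be sent to the slice $e+1$. Put $z_{d+1}=u_{d+1}=u_d=0$. For $e=d,d-1,\ldots,e_0$, let $\pi_e$ be the largest integer such that the number $u_{e-1}$ defined by
\begin{equation}\label{balance}
N_e=(p+1)z_e+u_{e-1}+(z_{e+1}-u_{e+1})
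\end{equation}
is at least $N_e/(2n)$. Then $u_{e-1}<N_e/(2n)+5(p+1)b_e$. If $0\le z_{e+1}-u_{e+1}\le2N_e/n$, it follows that $(1-3/n)N_e\le(p+1)z_e\le N_e$. By descending induction, $\pi_e>0$ and
\begin{equation}\label{sizes}
z_e=\frac{N_e}n\big(1+O(1/n)\big)\quad(e\le d),\qquad\frac{u_e}{z_e}=\frac12+O(1/n)\quad(e<d).
\end{equation}
Adding up \eqref{balance} over $e$, we obtain
\begin{equation}\label{total}
n\sum_ez_e=\sum_{e=0}^dN_e+O_n(1)=\binom{n+d-1}d+O_n(1).
\end{equation}

\medskip
\noindent
\emph{A weighted inequality in each slice.}
\medskip

Fix $e$ with $e_0<e\le d$. We declare the pencils of $Z_e$ double and those of $Z_{e-1}$ optional. The pencils of $Z_{e+1}$ are optional if $e\le d-2$, and simple if $e=d-1$. Give an optional point the weight
$$w_e(v)=\frac{u_{e-1}}{z_{e-1}}\ \text{ if }v\in Z_{e-1},\qquad w_e(v)=1-\frac{u_{e+1}}{z_{e+1}}\ \text{ if }v\in Z_{e+1},$$
and put $w_e(v)=0$ for all the other points. By \eqref{sizes} the weights of the optional points are $\frac12+O(1/n)$, so they lie in $[\frac13,\frac23]$. By \eqref{balance} their sum is the number $R$ of Section~\ref{secSlice}. In the notation of that section, our choice of $e_0$ gives
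$$\rho=\frac{2^pR}{N_e}+O(2^p/n^2),\qquad m=\frac{2^p|Z|}{N_e}+O(2^p/n^2).$$
Since $|Z|\ge z_{e-1}$, we get $m=2\rho(1+O(1/n))$ and $\rho\ge2^p/(4p)$. The conditions on the numbers of small pencils hold as well. Thus Proposition~\ref{propSlice} applies, and either of its inequalities implies
\begin{equation}\label{weighted}
\delta_e(Y)\le\sum_{v\in Y}w_e(v)+O_n(e^{108}).
\end{equation}
Here $Y$ is any subset of $\mathcal Z=Z_{e_0}\cup\cdots\cup Z_{d-1}$, and $\delta_e(Y)$ is the codimension in $U_e^*$ after deleting the optional points which belong to $Y$. Note that $\sum_ew_e(v)\le1$ for every $v\in\mathcal Z$.

\medskip
\noindent
\emph{The choice of the adjacent slices.}
\medskip

For $X\subset\mathcal Z$ put $r_e(X)=\delta_e(\mathcal Z)-\delta_e(\mathcal Z\setminus X)$. This is the rank of the optional points of $X$ modulo the double and simple points of the slice $e$, so it is the rank function of a matroid on $\mathcal Z$. The matroid union theorem of Edmonds and Nash-Williams (see \cite[Section~11.3]{Oxl}) states that
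$$\max\sum_er_e(X_e)=\min_{Y\subset\mathcal Z}\Big(|Y|+\sum_er_e(\mathcal Z\setminus Y)\Big),$$
where the maximum is over families of pairwise disjoint subsets $X_e\subset\mathcal Z$. For a family attaining it, \eqref{weighted} gives
$$\sum_e\delta_e(\mathcal Z\setminus X_e)=\max_{Y\subset\mathcal Z}\Big(\sum_e\delta_e(Y)-|Y|\Big)=O_n(d^{109}).$$
We may assume that $X_e$ consists of optional points of the slice $e$. Put $\sigma(v)=e$ for $v\in X_e$ and $\sigma(v)=d-1$ for $v\in Z_d$, and send each remaining point to either adjacent slice.

By Lemma~\ref{lemPencil}, each $Z_e$ satisfies a relation in $U_e^*$ with nonzero coefficients, so Lemma~\ref{lemSlices} applies. Its codimensions are the numbers $\delta_e(\mathcal Z\setminus X_e)$ for $e>e_0$, and those with $e\le e_0$ add up to $O_n(1)$. By \eqref{total} we obtain a regular zero of length $\frac1n\binom{n+d-1}d+O_n(d^{109})$, as required.
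\end{proof}

\begin{remark}
By Lemma~\ref{lemZero}, the real linear forms in Theorem~\ref{main} can be chosen in any nonempty open set. After dehomogenizing, this says that every measure on $\RR^{n-1}$ with finite moments has a cubature formula of degree $d$, with weights of arbitrary sign, whose nodes lie in a prescribed nonempty open set and number at most $\frac1n\binom{n+d-1}d+O_n(d^c)$.
\end{remark}

\end{document}
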